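\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Urm}{\mathrm{U}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\title{A growth gap in groups of finite exponent and almost laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F50, 20F65, 20F69, 11R18, 60B15}

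\begin{document}

\begin{abstract}
We show that in an infinite group of exponent $q$, the ball of radius $n$ for any finite generating set has at least $\exp(n^{c/q})$ elements, where $c>0$ is an absolute constant. This proves Grigorchuk's gap conjecture, with parameter $c/q$, for groups of exponent $q$. The main step is an arithmetic stability theorem for almost laws: if unitary $d\times d$ matrices satisfy $x^q=1$ up to a polynomially small error on a ball of polynomial radius, then they are close to matrices that generate a finite group.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Bre}, E. Breuillard proved a height gap theorem for finite subsets of $\GL_d(\Qbar)$. One of its main applications is a lower bound on the growth of a non-virtually solvable subgroup of $\GL_d(\C)$ that depends neither on the subgroup nor on its generators \cite{Bre2}. L. Chen, S. Hurtado and H. Lee \cite{CHL} found a short proof of the height gap, in which an \emph{almost law} is played against the fact that a nonzero algebraic integer has norm at least one.

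For groups that are not linear, the expected lower bound on growth is Grigorchuk's gap conjecture. Its version with parameter $\beta>0$ says that a finitely generated group is either virtually nilpotent or grows at least like $\exp(n^{\beta})$; see \cite{Gri}, where this is called $G^*(\beta)$. It is open for every $\beta$. It holds with $\beta=1/2$ for residually nilpotent groups and with $\beta=1/6$ for residually solvable groups \cite{Gri,Wil}. Eberhard, Maini, Sabatini and Tracey \cite{EMST} recently obtained a gap for groups acting faithfully on a regular rooted tree, with $\beta$ depending on the degree. These results are proved by studying finite quotients. For groups without finite quotients, the best general bound we know of in the literature is the bound $n^{(\log\log n)^c}$ in Shalom and Tao's effective version \cite{ST} of Gromov's theorem \cite{Gro}.

In this article, we use almost laws and the arithmetic principle of \cite{CHL} to prove a uniform stretched exponential bound for all infinite finitely generated groups of finite exponent. The methods above do not reach these groups. Their complex linear quotients are finite by Burnside's theorem, and their residually finite quotients are finite by Zelmanov's theorem \cite{Zel}. Some of them, such as the Tarski monsters \cite{Ols}, are simple. Exponential growth is known for particular constructions, including free Burnside groups of large odd exponent \cite{Adi} and periodic quotients of hyperbolic groups \cite{Cou}. To our knowledge it is open in general.

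\subsection{Definitions}

We call a subset $F$ of a group \emph{symmetric} if $1\in F=F^{-1}$. The set $F^n$ of products of $n$ elements of $F$ is then the ball of radius $n$ in the group generated by $F$. A group has \emph{exponent} $q$ if it satisfies the law $x^q=1$; we do not require $q$ to be minimal. Throughout, $q\ge2$ is an integer.

Our main result needs the law only on a single ball.

\begin{theorem}\label{thm:gap}
There is an absolute constant $c\in(0,1)$ with the following property. Let $F$ be a finite symmetric subset of a group, let $n\ge1$, and suppose that $g^q=1$ for all $g\in F^n$. Then either
\begin{enumerate}
\item $F$ generates a finite group, or
\item $|F^n|\ge\exp(n^{c/q})$.
\end{enumerate}
\end{theorem}

In particular, infinite groups of finite exponent satisfy the isoperimetric inequality that defines uniform non-amenability, up to a power of a logarithm.

\begin{corollary}\label{cor:iso}
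Let $\Gamma$ be an infinite group of exponent $q$ generated by a finite symmetric set $F$. For every nonempty finite set $A\subset\Gamma$ there is $s\in F$ such that
$$|As\setminus A|\ge\frac{|A|}{4\,(\log(3|A|))^{q/c}}.$$
\end{corollary}

The gap also passes to finite products of solvable and Burnside varieties.

\begin{corollary}\label{cor:ext}
Let $\Gamma$ be generated by a finite symmetric set $F$. Suppose that $\Gamma$ has a finite subnormal series in which every factor is solvable or has exponent $q$. Then either $\Gamma$ is virtually nilpotent, or there is $a>0$ such that $|F^n|\ge\exp(an^{c/q})$ for all $n\ge1$.
\end{corollary}

We write $\|\cdot\|$ for the operator norm. A word is an \emph{$\e$-almost law} on a subset $X\subset\Urm(d)$ if all its values on $X$ lie within $\e$ of the identity $I$; compare \cite{Tho,CHL}. Theorem \ref{thm:gap} rests on the following stability result.

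\begin{theorem}\label{thm:law}
There is an absolute integer constant $C_1\ge1$ with the following property. Let $d\ge1$, $R=(2d)^{C_1q}$ and $0<\e\le1/R$. Let $S\subset\Urm(d)$ be a finite symmetric set such that $x^q$ is an $\e$-almost law on $S^R$. Then there is a map $s\mapsto s'$ from $S$ to $\Urm(d)$, preserving the identity and inverses, such that
$$\|s-s'\|\le3\e\quad\text{for all }s\in S,$$
and the matrices $s'$ generate a finite group of exponent $q$.
\end{theorem}

\begin{remark}
The point of Theorem \ref{thm:law} is that, for fixed $q$, both the radius and the inverse of the permitted error are polynomial in $d$. This is what produces a stretched exponential bound in Theorem \ref{thm:gap}.
\end{remark}

\begin{remark}
Our parameter $c/q$ depends on the exponent, so we do not obtain a single $\beta$ for all groups of finite exponent. Both theorems use the classification of finite simple groups, through a diameter bound from \cite{EMST}. These points are discussed in Section \ref{sec:remarks}.
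\end{remark}

\subsection{Idea of the proof of Theorem \ref{thm:gap}}

Suppose first that $\Gamma$ is infinite, has exponent $q$ and has polynomial growth. Ozawa's proof of Gromov's theorem \cite{Oza} gives an isometric action of $\Gamma$ on a finite dimensional Euclidean space with no fixed point. The linear part of this action is finite by Burnside's theorem. Its kernel acts by translations of finite order, hence trivially. So the orbits are finite and there is a fixed point, a contradiction.

Now assume only that $|F^n|\le2^D$, where $D$ is a small power of $n$. A quantitative form of Ozawa's argument gives an \emph{approximate} action, in dimension $d\le D^{O(1)}$ and with error $D^{O(1)}n^{-1/2}$. On a large ball, $x^q$ is an almost law for its linear part, and we need a substitute for Burnside's theorem.

The eigenvalues of a matrix $A$ in this ball are close to $q$-th roots of unity. Rounding them gives an algebraic integer $\chi(A)$ close to $\Tr A$. Take $2d^2$ matrices $A_i$ and $2d^2$ matrices $B_j$, and consider
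$$Q=\prod_{\sigma}\sigma\Big(\det\big(\chi(A_iB_j)\big)_{i,j}\Big),$$
where $\sigma$ runs over the embeddings of the $q$-th cyclotomic field in $\C$. The matrix $(\Tr(A_iB_j))$ has rank at most $d^2$. Hence in one factor of $Q$ half of the singular values are tiny, while in every factor all of them are polynomially bounded. Since $Q$ is an integer, it vanishes.

So $\chi(AB)$ is a kernel of rank less than $2d^2$, with no error term. Such a kernel defines a representation of small dimension in which all short approximate relations become exact. Burnside's theorem applies to this representation, and the argument of the first paragraph can then be completed.

Several ideas here come from earlier work. The integer $Q$ is modeled on the one in \cite{CHL}. Forcing Hankel determinants to vanish by integrality is the method of the Borel--Dwork rationality criterion \cite{Dwo}, and we were guided by its use in Dimitrov's proof of the Schinzel--Zassenhaus conjecture \cite{Dim}. The passage from a Hankel matrix of finite rank to a representation is classical \cite{Fli}, and the truncated form we need is a flat extension argument as in \cite{CF}. The analytic step follows \cite{Oza}, which builds on \cite{EK}; see also \cite{BDKY,EO}.

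\subsection{Organization of the article}
Section \ref{sec:background} collects the facts we need about linear groups, approximate homomorphisms and entropy. We prove Theorem \ref{thm:law} in Section \ref{sec:law}, and Theorem \ref{thm:gap} and its corollaries in Section \ref{sec:gap}. Section \ref{sec:remarks} concerns the dependence on $q$.

\section{Background}\label{sec:background}

A \emph{word} in a symmetric set $S$ is a finite sequence $w=s_1\cdots s_\ell$ of elements of $S$. We write $|w|=\ell$ for its length, $\overline w$ for its product, and $w^{-1}$ for the word $s_\ell^{-1}\cdots s_1^{-1}$. Any map $\rho$ from $S$ to a monoid is extended to words by $\rho(w)=\rho(s_1)\cdots\rho(s_\ell)$. All implied constants are absolute.

\subsection{Linear groups of finite exponent}

\begin{theorem}[Burnside; see {\cite[Theorem 9.4]{Lam}}]\label{thm:burnside}
A subgroup of $\GL_m(\C)$ of exponent $q$ has at most $q^{m^3}$ elements.
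\end{theorem}

A standard linearization shows that the law can be tested on a ball.

\begin{lemma}\label{lem:linear}
Let $X\subset\GL_m(\C)$ be symmetric. If $g^q=I$ for all $g\in X^{m^{2q}}$, then the group generated by $X$ has exponent $q$.
\end{lemma}

\begin{proof}
The map $\Phi(g)=(g^{\otimes q},1)$ is multiplicative, with values in the algebra $M_m(\C)^{\otimes q}\oplus\C$ of dimension $m^{2q}+1$. Let $Y_j$ be the span of $\Phi(X^j)$. Since $Y_{j+1}=\sum_{x\in X}\Phi(x)Y_j$, these spaces increase strictly until they become constant. So $Y_{m^{2q}}$ contains $\Phi(g)$ for every $g\in\langle X\rangle$. By hypothesis, the linear map $(g_1\otimes\dots\otimes g_q,z)\mapsto g_1\cdots g_q-zI$ vanishes on $Y_{m^{2q}}$.
\end{proof}

For a finite group $G$, let $\diam(G)$ be the least $L$ such that $X^L=G$ for every symmetric generating set $X$.

\begin{theorem}[{\cite[Theorem 1.1]{EMST}}]\label{thm:emst}
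Let $G$ be a finite group of exponent $q$ whose nonabelian composition factors have order at most $B$, where $B\ge3$. Then
$$\diam(G)=O\big(qB\,(1+\log|G|)^{31+5\log B}\big).$$
\end{theorem}

The statement in \cite{EMST} is sharper. In place of $B$ and $\log B$ it has the maxima of $\diam(T)$ and of $\log\diam(T)/\log m(T)$ over the nonabelian composition factors $T$, both taken to be at least $1$. Here $m(T)\ge5$ is the least index of a proper subgroup of $T$.

\begin{proposition}\label{prop:diam}
There is an absolute integer constant $C_0\ge1$ such that every subgroup $G\le\GL_m(\C)$ of exponent $q$ is finite and satisfies $\diam(G)\le(2m)^{C_0q}$.
\end{proposition}

\begin{proof}
We first check, using the classification, that a nonabelian finite simple group $T$ of exponent $q$ has $\log|T|=O((\log q)^3)$. If the alternating group $A_k$ is a section of $T$, then every odd prime up to $k$ divides $q$, so $k=O(\log q)$. This settles the alternating groups. Suppose that $T$ is of Lie type, of rank $r$ over the field with $\ell$ elements. For $r>8$ its Weyl group contains $A_{\lfloor r/2\rfloor}$, so $r=O(\log q)$. Also $T$ has an element of order at least $(\ell-1)/2$, so $\ell=O(q)$. Since $|T|\le\ell^{O(r^2)}$, the estimate follows. The sporadic groups only affect the constant.

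Theorem \ref{thm:burnside} gives $\log|G|\le m^3\log q$. By Theorem \ref{thm:emst}, if $G$ is nontrivial then
$$\log\diam(G)=O\big((\log q)^3(\log m+\log q)\big)=O(q\log(2m)).\qedhere$$
\end{proof}

\subsection{Approximate homomorphisms}

\begin{theorem}[Kazhdan \cite{Kaz}; see also {\cite[Theorem 1.2]{GH}}]\label{thm:kazhdan}
Let $G$ be a finite group and $0<\e<1/200$. If $f\colon G\to\Urm(d)$ satisfies $\|f(g)f(h)-f(gh)\|\le\e$ for all $g,h\in G$, then there is a homomorphism $f'\colon G\to\Urm(d)$ with $\|f(g)-f'(g)\|\le2\e$ for all $g\in G$.
\end{theorem}

\subsection{Cocycles and entropy}

A \emph{cocycle} for a unitary representation $\pi$ of $\Gamma$ on a Hilbert space $\Hcal$ is a map $b\colon\Gamma\to\Hcal$ with $b(gh)=b(g)+\pi(g)b(h)$. For $v\in\Hcal$ we write $vv^*$ for the operator $\xi\mapsto\langle\xi,v\rangle v$. The Hilbert--Schmidt norm is denoted by $\|\cdot\|_{\mathrm{HS}}$, and $[X,Y]=XY-YX$.

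For a finitely supported probability measure $p$ on $\Gamma$, let $H(p)=-\sum_xp(x)\log p(x)$, and let $(sp)(x)=p(s^{-1}x)$. The following inequality is of the kind used in \cite{EK,BDKY,Oza}.

\begin{lemma}\label{lem:entropy}
Let $\mu$ and $p$ be finitely supported probability measures on $\Gamma$, with $\mu\ge1/K$ on its support. Put $p'=\mu*p$. For every $f\colon\Gamma\to\C$,
$$\sum_s\mu(s)\,\big|\E_{sp}f-\E_{p'}f\big|^2\le2K\big(H(p')-H(p)\big)\Var_{p'}(f).$$
\end{lemma}

\begin{proof}
We have $p'=\sum_s\mu(s)\,sp$. So for $s$ in the support of $\mu$, the density $r_s=sp/p'$ takes values in $[0,K]$ and has $p'$-mean $1$. On $[0,K]$, Taylor's formula at $1$ gives $r\log r-r+1\ge(r-1)^2/(2K)$. Therefore
$$H(p')-H(p)=\sum_s\mu(s)\,\E_{p'}[r_s\log r_s]\ge\frac1{2K}\sum_s\mu(s)\,\E_{p'}\big[(r_s-1)^2\big].$$
Now apply the Cauchy--Schwarz inequality to
$\E_{sp}f-\E_{p'}f=\E_{p'}[(r_s-1)(f-\E_{p'}f)]$.
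\end{proof}

\section{Proof of Theorem \ref{thm:law}}\label{sec:law}

Let $C_1=2C_0+7$, where $C_0$ comes from Proposition \ref{prop:diam}, and put $N=2d^2$. Then $R=(2d)^{C_1q}$ is divisible by $8$, exceeds $200$, and satisfies
\begin{equation}\label{eq:R}
R>(Nd)^{2q},\qquad R\ge8qN^{2q},\qquad R\ge24\,(2N)^{C_0q}.
\end{equation}
In particular $\e<1/q$ and $N\le R/8$.

\subsection{Rounding the trace}

Write a complex number of modulus $1$ as $\lambda=\zeta\exp(i\vartheta)$, with $\zeta^q=1$ and $|\vartheta|\le\pi/q$. Then
$$|\lambda^q-1|\ge2q|\vartheta|/\pi\ge|\lambda-\zeta|.$$
So every eigenvalue of a matrix $A\in S^R$ is within $\e$ of a $q$-th root of unity. This root is unique, since distinct $q$-th roots of unity are at least $4/q$ apart. Let $\widetilde A$ be the unitary matrix obtained from the spectral decomposition of $A$ by replacing each eigenvalue with that root. Then $\|A-\widetilde A\|\le\e$. Define
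$$\chi(A)=\Tr\widetilde A.$$
This is an algebraic integer in the $q$-th cyclotomic field, and it depends only on the eigenvalues of $A$.

\begin{lemma}\label{lem:round}
Let $A,B\in S^R$.
\begin{enumerate}
\item We have $|\chi(A)-\Tr A|\le d\e$, and every Galois conjugate of $\chi(A)$ has modulus at most $d$.
\item If $\|A-B\|\le1/q$, then $\chi(A)=\chi(B)$.
\item If $\chi(A)=d$, then $\|A-I\|\le\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. In (3), a sum of $d$ roots of unity equals $d$ only if all of them are $1$, so $\widetilde A=I$.

For (2), note that $\|\widetilde A-\widetilde B\|<3/q$. Suppose that some $\zeta$ has larger multiplicity as an eigenvalue of $\widetilde A$ than of $\widetilde B$. Then there is a unit vector $x\in\ker(\widetilde A-\zeta)$ orthogonal to $\ker(\widetilde B-\zeta)$. It satisfies $\|(\widetilde A-\widetilde B)x\|=\|(\zeta-\widetilde B)x\|\ge4/q$, which is impossible. So all multiplicities agree.
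\end{proof}

The arithmetic enters only in the next lemma.

\begin{lemma}\label{lem:rank}
The matrix $(\chi(AB))_{A,B\in S^{R/2}}$ has rank less than $N$.
\end{lemma}

\begin{proof}
Let $M=(\chi(A_iB_j))$ be an $N\times N$ submatrix, and let $M_0=(\Tr(A_iB_j))$. The matrix $M_0$ has rank at most $d^2$, and $\|M-M_0\|\le Nd\e$ by Lemma \ref{lem:round}(1). Hence at least $d^2$ of the singular values of $M$ are at most $Nd\e$. All of them are at most $Nd$, so
$$|\det M|\le(Nd)^N\e^{d^2}.$$
For every embedding $\sigma$ of the $q$-th cyclotomic field in $\C$, the entries of $\sigma(M)$ have modulus at most $d$, so $|\sigma(\det M)|\le(Nd)^N$. There are at most $q$ embeddings. By \eqref{eq:R}, the rational integer $Q=\prod_\sigma\sigma(\det M)$ satisfies
$$|Q|\le(Nd)^{qN}\e^{d^2}=\big((Nd)^{2q}\e\big)^{d^2}<1.$$
Thus $Q=0$, and so $\det M=0$.
\end{proof}

\subsection{An exact representation}

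\begin{lemma}\label{lem:exact}
There are a nonzero complex vector space $V$ of dimension less than $N$ and a map $\rho\colon S\to\mathrm{End}(V)$ such that, for every word $w$ in $S$ with $|w|\le R/8$,
\begin{equation}\label{eq:relations}
\|\overline w-I\|\le1/q\quad\Longrightarrow\quad\rho(w)=\mathrm{id}_V\quad\Longrightarrow\quad\|\overline w-I\|\le\e.
\end{equation}
\end{lemma}

\begin{proof}
We work in the complex group algebra of $\langle S\rangle$, and write $[A]$ for the basis element corresponding to $A$. Let $W_j$ be the span of the $[A]$ with $A\in S^j$, and extend $\chi$ linearly to $W_R$. For $j\le R/2$, the formula $(x,y)\mapsto\chi(xy)$ defines a bilinear form on $W_j$. It is symmetric, because $AB$ and $BA$ have the same eigenvalues. Its rank $r_j$ is nondecreasing in $j$, and $1\le r_j<N$ by Lemma \ref{lem:rank}. So there is $k$ with
$$R/4\le k<R/4+N\qquad\text{and}\qquad r_k=r_{k+1}.$$

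Let $Z$ be the radical of the form on $W_{k+1}$, and let $V=W_{k+1}/Z$. Then $\dim V=r_{k+1}$. The image of $W_k$ in $V$ has dimension at least $r_k$, so $W_{k+1}=W_k+Z$. It follows that
\begin{equation}\label{eq:flat}
\text{every element of $W_{k+1}$ orthogonal to $W_k$ lies in $Z$.}
\end{equation}

Let $s\in S$ and $x\in W_k\cap Z$. For $y\in W_k$ we have $\chi(y[s]x)=0$, since $y[s]\in W_{k+1}$. By \eqref{eq:flat}, $[s]x\in Z$. We can therefore define $\rho(s)\in\mathrm{End}(V)$ by
$$\rho(s)(x+Z)=[s]x+Z\qquad(x\in W_k).$$
Let $V_j$ be the image of $W_j$ in $V$. For $j\le k$ we have $V_{j+1}=\sum_s\rho(s)V_j$, so these spaces increase strictly until they reach $V$. As $\dim V<N\le k$, we get $V_N=V$.

Now let $|w|\le R/8$, so that $|w|+N\le k$. By induction on $|w|$,
$$\rho(w)([A]+Z)=[\overline wA]+Z\qquad(A\in S^N).$$
Suppose that $\|\overline w-I\|\le1/q$. Lemma \ref{lem:round}(2) gives $\chi(B\overline wA)=\chi(BA)$ for all $A\in S^N$ and $B\in S^k$. By \eqref{eq:flat}, $[\overline wA]-[A]\in Z$, so $\rho(w)$ is the identity on $V_N=V$.

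Finally, suppose that $\rho(w)=\mathrm{id}_V$. Then $[\overline w]-[I]\in Z$, so $\chi(\overline w)=\chi(I)=d$. Lemma \ref{lem:round}(3) gives $\|\overline w-I\|\le\e$.
\end{proof}

\subsection{End of the proof}

The first implication in \eqref{eq:relations} gives $\rho(I)=\mathrm{id}_V$ and $\rho(s)\rho(s^{-1})=\mathrm{id}_V$. So $\rho(S)$ is a symmetric subset of $\GL(V)$. Let $G$ be the group it generates.

If $|w|\le N^{2q}$, then $w^q$ has length at most $R/8$ by \eqref{eq:R}, and $\|\overline w^{\,q}-I\|\le\e<1/q$. Hence $\rho(w)^q=\mathrm{id}_V$. By Lemma \ref{lem:linear}, $G$ has exponent $q$. By Proposition \ref{prop:diam} and \eqref{eq:R}, $G$ is finite and $\diam(G)\le R/24$.

For each $g\in G$ choose a word $w_g$ of length at most $R/24$ with $\rho(w_g)=g$, and put $f(g)=\overline{w_g}\in\Urm(d)$. Apply the second implication in \eqref{eq:relations} to the words $w_gw_hw_{gh}^{-1}$ and $s\,w_{\rho(s)}^{-1}$. We obtain
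$$\|f(g)f(h)-f(gh)\|\le\e\qquad\text{and}\qquad\|s-f(\rho(s))\|\le\e.$$
Theorem \ref{thm:kazhdan} gives a homomorphism $f'\colon G\to\Urm(d)$ within $2\e$ of $f$. The matrices $s'=f'(\rho(s))$ have all the required properties. \qed

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

\subsection{An almost invariant subspace}

The next proposition is the quantitative form of Ozawa's argument mentioned in the introduction. It makes no assumption on torsion.

\begin{proposition}\label{prop:subspace}
Let $F$ be a finite symmetric set generating an infinite group $\Gamma$. Let $D\ge2$ and $n\ge4D$ be integers with $|F|\le3D$ and $|F^n|\le2^D$. Let $\mu$ be the average of the point mass at $1$ and the uniform measure on $F$, and put
$$\eta=D^{32}n^{-1/2}.$$
Then there are a unitary representation $(\pi,\Hcal)$ of $\Gamma$, a cocycle $b$ for $\pi$, and an orthogonal projection $P$ of rank at most $D^{14}$, such that
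\begin{enumerate}
\item $\|[\pi(s),P]\|\le\eta$ and $\|b(s)\|\le3D$ for all $s\in F$,
\item $\|\sum_s\mu(s)b(s)\|\le\eta$, and
\item $\sum_s\mu(s)\|Pb(s)\|^2\ge1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $p_t=\mu^{*t}$, and note that $\mu(s)\ge1/(6D)$ for all $s\in F$.

\smallskip
\emph{Step 1: the cocycle.}
Let $M$ be the operator of left convolution by $\mu$ on $\ell^2(\Gamma)$. It is self-adjoint, with spectrum in $[0,1]$. Since
$$\|M\|^n\ge\|p_n\|_{\ell^2}\ge|F^n|^{-1/2}\ge2^{-D/2},$$
we have $\|M\|>1-D/n$. As $\Gamma$ is infinite, $1$ is not an eigenvalue of $M$, so it is not an isolated point of the spectrum. Hence the spectrum contains a number $\theta$ with
$$1-D/n\le\theta<1.$$
A sequence of approximate unit eigenvectors for $\theta$ defines an exact eigenvector in an ultrapower $(\pi,\Hcal)$ of the left regular representation. So there is $v\ne0$ in $\Hcal$ with $\sum_s\mu(s)\pi(s)v=\theta v$. Normalize it by $(1-\theta^2)\|v\|^2=1$, and put
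$$b(g)=\pi(g)v-v,\qquad u_s=\pi(s)v-\theta v.$$
Then $\sum_s\mu(s)u_s=0$ and $\sum_s\mu(s)\|u_s\|^2=1$. Moreover,
$$\sum_s\mu(s)\|b(s)\|^2=\frac2{1+\theta}\le2,\qquad
\Big\|\sum_s\mu(s)b(s)\Big\|^2=\frac{1-\theta}{1+\theta}\le\frac Dn.$$
This proves (2), and gives $\|b(s)\|\le\sqrt{12D}\le3D$.

\smallskip
\emph{Step 2: a covariance operator.}
Let $m=\lfloor n/(4D)\rfloor$. Since $H(p_{2m})\le\log|F^n|\le D$, there is an integer $t$ with $m<t\le2m$ and
\begin{equation}\label{eq:increment}
H(p_t)-H(p_{t-1})\le D/m\le2D/t.
\end{equation}
We have $t\ge n/(4D)$ and $\theta^t\ge1-tD/n\ge1/2$. Define
$$T(X)=\sum_s\mu(s)\pi(s)X\pi(s)^{-1},\qquad
\Sigma=\sum_s\mu(s)u_su_s^*,\qquad
\Omega=\frac1t\sum_{j=0}^{t-1}T^j(\Sigma).$$
The operators $\Sigma$ and $\Omega$ are positive, have finite rank, and have trace $1$. From $T(vv^*)=\theta^2vv^*+\Sigma$ we get
\begin{equation}\label{eq:cov}
T^t(vv^*)-\theta^{2t}vv^*=\sum_{j=0}^{t-1}\theta^{2(t-1-j)}T^j(\Sigma)\le t\,\Omega.
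\end{equation}

Fix $\xi\in\Hcal$ and let $f(x)=\langle\pi(x)v,\xi\rangle$. By \eqref{eq:cov}, $\Var_{p_t}(f)\le t\langle\Omega\xi,\xi\rangle$. Also
$$\E_{sp_{t-1}}f-\E_{p_t}f=\theta^{t-1}\langle u_s,\xi\rangle.$$
Lemma \ref{lem:entropy} with $K=6D$, together with \eqref{eq:increment}, gives $\frac14\langle\Sigma\xi,\xi\rangle\le24D^2\langle\Omega\xi,\xi\rangle$. That is,
\begin{equation}\label{eq:dominate}
\Sigma\le96D^2\,\Omega.
\end{equation}
On the other hand, $\Omega$ is almost invariant:
$$\sum_s\mu(s)\|[\pi(s),\Omega]\|_{\mathrm{HS}}^2
=2\Tr\big((\Omega-T(\Omega))\Omega\big)
=\frac2t\Tr\big((\Sigma-T^t(\Sigma))\Omega\big)\le\frac2t.$$
Consequently, for all $s\in F$,
\begin{equation}\label{eq:invariant}
\|[\pi(s),\Omega]\|_{\mathrm{HS}}\le\sqrt{12D/t}\le7Dn^{-1/2}.
\end{equation}

\smallskip
\emph{Step 3: the projection.}
Let $J=1200D^3$. Counted with multiplicity, at most $J$ eigenvalues of $\Omega$ are at least $1/J$. So $[1/J,2/J]$ contains an open interval of length at least $1/(2J^2)$ that is free of eigenvalues. Let $P$ be the spectral projection of $\Omega$ for the eigenvalues above this interval. Its rank is at most $J\le D^{14}$.

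Take an orthonormal basis $(e_i)$ of $\Hcal$ with $\Omega e_i=\lambda_ie_i$. Then
$$\|[\pi(s),\Omega]\|_{\mathrm{HS}}^2=\sum_{i,j}|\lambda_i-\lambda_j|^2\,|\langle\pi(s)e_i,e_j\rangle|^2.$$
Similarly, $\|[\pi(s),P]\|_{\mathrm{HS}}^2$ is the sum of $|\langle\pi(s)e_i,e_j\rangle|^2$ over the pairs for which $\lambda_i$ and $\lambda_j$ lie on opposite sides of the interval. By \eqref{eq:invariant},
$$\|[\pi(s),P]\|\le14J^2Dn^{-1/2}\le2^{25}D^7n^{-1/2}\le\eta.$$
This completes (1).

By \eqref{eq:dominate}, the positive operator $(1-P)\Sigma(1-P)$ has norm at most $192D^2/J$. Its rank is at most $|F|\le3D$, so its trace is less than $1/2$. Hence $\sum_s\mu(s)\|Pu_s\|^2\ge1/2$. The vectors $Pu_s$ have $\mu$-mean zero, and $Pb(s)-Pu_s$ does not depend on $s$. This gives (3).
\end{proof}

\subsection{End of the proof}

Suppose that $F$ generates an infinite group $\Gamma$, and that $g^q=1$ for all $g\in F^n$. Then $|F|\ge3$, so $D=\lceil\log_2|F^n|\rceil\ge2$. Let $C_2=200C_1$. We will show that
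\begin{equation}\label{eq:goal}
n<D^{C_2q}.
\end{equation}
This is enough. Indeed, $x=\log|F^n|\ge\log3$ satisfies $D\le3x\le x^{13}$, so \eqref{eq:goal} proves the theorem with $c=1/(13C_2)$.

Assume that \eqref{eq:goal} fails. We first reduce the number of generators. Choose $s_1,\dots,s_k\in F$ generating $\Gamma$, with $s_i\notin\langle s_1,\dots,s_{i-1}\rangle$ for all $i$. For $j\le k$, the $2^j$ products $s_1^{a_1}\cdots s_j^{a_j}$ with $a_i\in\{0,1\}$ are distinct, as one sees from the last index at which two exponent sequences differ. So $\min(k,n)\le D$, and hence $k\le D$. Keeping $D$ fixed, we replace $F$ with $\{1,s_1^{\pm1},\dots,s_k^{\pm1}\}$. Now $|F|\le3D$.

Let $\mu,\eta,\pi,b,P$ be as in Proposition \ref{prop:subspace}. Let $U=P\Hcal$ and $d=\dim U$; by (3), $d\ge1$. Put $R=(2d)^{C_1q}$, so that $R\le D^{15C_1q}$. Since $n\ge D^{200C_1q}$, we have
\begin{equation}\label{eq:small}
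3R\le n\qquad\text{and}\qquad\eta\le\frac1{10^4D^2q^2R^4}.
\end{equation}

\subsubsection{The linear part}

For $s\in F$, the compression $X_s=P\pi(s)|_U$ has all its singular values in $[1-\eta,1]$. Let $\tau(s)$ be the unitary factor in its polar decomposition, so that $\|\tau(s)-X_s\|\le\eta$. We have $\tau(1)=I$, and $\tau(s^{-1})=\tau(s)^{-1}$ because $X_{s^{-1}}=X_s^*$. Also $\|\tau(s)P-P\pi(s)\|\le2\eta$. By induction, every word $w$ in $F$ satisfies
$$\|\tau(w)P-P\pi(\overline w)\|\le2\eta|w|.$$
If $|w|\le R$, then $\overline w^{\,q}=1$, so $\|\tau(w)^q-I\|\le2qR\eta$. Thus $x^q$ is an $\e$-almost law on $\tau(F)^R$, with $\e=2qR\eta\le1/R$.

Theorem \ref{thm:law} gives unitary operators $\tau'(s)$ on $U$, within $6qR\eta$ of $\tau(s)$, which form a symmetric generating set of a finite group $G$ of exponent $q$. By Proposition \ref{prop:diam}, $\diam(G)\le R$. Put $\delta=7qR\eta$. The same induction gives
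\begin{equation}\label{eq:intertwine}
\|\tau'(w)P-P\pi(\overline w)\|\le\delta|w|.
\end{equation}

\subsubsection{The translation part}

For a word $w=s_1\cdots s_\ell$ in $F$, define
$$\beta(w)=\sum_{j=1}^{\ell}\tau'(s_1\cdots s_{j-1})Pb(s_j)\in U.$$
Then $\beta(ww')=\beta(w)+\tau'(w)\beta(w')$ and $\|\beta(w)\|\le3D|w|$. Expanding $b(\overline w)$ by the cocycle identity and using \eqref{eq:intertwine}, we get
\begin{equation}\label{eq:compare}
\|\beta(w)-Pb(\overline w)\|\le\tfrac32D\delta|w|^2.
\end{equation}

Suppose that $|w|\le3R$ and $\tau'(w)=I$. Then $\beta(w^q)=q\beta(w)$, while $b(\overline w^{\,q})=b(1)=0$. Applying \eqref{eq:compare} to $w^q$ gives
\begin{equation}\label{eq:translation}
\|\beta(w)\|\le\gamma/2,\qquad\text{where }\gamma=27DqR^2\delta=189Dq^2R^3\eta.
\end{equation}

For each $g\in G$ choose a word $w_g$ of length at most $R$ with $\tau'(w_g)=g$, and put $z(g)=\beta(w_g)$. Then $\|z(g)\|\le3DR$. Given $g\in G$ and $s\in F$, let $h=g\tau'(s)$. Both words $w_{h^{-1}}w_gs$ and $w_{h^{-1}}w_h$ satisfy \eqref{eq:translation}, and
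$$\beta(w_{h^{-1}}w_gs)-\beta(w_{h^{-1}}w_h)=h^{-1}\big(z(g)+gPb(s)-z(h)\big).$$
Hence
\begin{equation}\label{eq:orbit}
\|z(g)+gPb(s)-z(g\tau'(s))\|\le\gamma.
\end{equation}

\subsubsection{The contradiction}

Choose $g$ uniformly in $G$, and choose $s$ independently with law $\mu$. Then $g\tau'(s)$ is also uniform in $G$, so \eqref{eq:orbit} gives
$$\E\|z(g)+gPb(s)\|^2\le\E\|z(g)\|^2+6DR\gamma+\gamma^2.$$
Expanding the square and using parts (2) and (3) of Proposition \ref{prop:subspace}, we also have
$$\E\|z(g)+gPb(s)\|^2\ge\E\|z(g)\|^2-6DR\eta+\tfrac12.$$
Therefore $\frac12\le6DR(\eta+\gamma)+\gamma^2$. But \eqref{eq:small} gives $\eta\le\gamma\le1/(50DR)$, so the right-hand side is less than $1/4$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:gap}. \qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
We use the averaging argument of Coulhon and Saloff-Coste \cite{CSC}. Let $n=\lceil(\log(3|A|))^{q/c}\rceil$. By Theorem \ref{thm:gap}, $|F^n|\ge3|A|$. Since $\sum_{g\in\Gamma}|Ag\cap A|=|A|^2$, some $g\in F^n$ has $|Ag\setminus A|\ge|A|/2$. The function $g\mapsto|Ag\setminus A|$ is subadditive, so some $s\in F$ has $|As\setminus A|\ge|A|/(2n)$. Finally, $n\le2(\log(3|A|))^{q/c}$.
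\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ext}]
Suppose that no such $a$ exists. Then $\Gamma$ and its finitely generated subgroups have subexponential growth. Moreover, no finitely generated subgroup has an infinite quotient of exponent $q$. Indeed, the generators of such a subgroup would lie in some $F^L$, and Theorem \ref{thm:gap} would give $|F^{Ln}|\ge\exp(n^{c/q})$ for all $n$.

Refine the given series to $\Gamma=\Gamma_0\trianglerighteq\dots\trianglerighteq\Gamma_r=1$, with every factor abelian or of exponent $q$. Suppose that $\Gamma_i$ is finitely generated. If $\Gamma_i/\Gamma_{i+1}$ has exponent $q$, then it is finite, so $\Gamma_{i+1}$ is finitely generated. If it is abelian, we use Rosset's theorem \cite{Ros}: in a finitely generated group of subexponential growth, a normal subgroup with solvable quotient is finitely generated.

By induction, every factor is finite or finitely generated abelian, so $\Gamma$ is virtually polycyclic. A polycyclic group of subexponential growth is virtually nilpotent \cite{Wol}.
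\end{proof}

\section{Remarks about the dependence on the exponent}\label{sec:remarks}

The diameter bound of \cite{EMST} is needed only to make the estimates independent of the number of generators. Each finite group in the proof has exponent $q$ and is generated by at most $|F|$ elements. By Zelmanov's theorem \cite{Zel}, its order is bounded by an integer depending only on $|F|$ and $q$. If we multiply $R$ by this integer and omit Theorem \ref{thm:emst}, the same proof gives $|F^n|\ge\exp(an^{c/q})$, with $a>0$ depending on $|F|$ and $q$.

Proposition \ref{prop:subspace} does not involve $q$, and the proof of Proposition \ref{prop:diam} loses only a power of $\log q$ in the exponent. The factor $q$ in the exponent of $R$ has two sources. One is the tensor power in Lemma \ref{lem:linear}. The other is Lemma \ref{lem:rank}, where the gain at one embedding has to pay for the trivial bound at all the others. For a finite group, the Galois conjugates of a character are characters of the same degree. We do not know how to use this fact for $\chi$ before the finite group has been constructed.

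\begin{question}
Does Theorem \ref{thm:law} hold with $R=K(q)\,d^{C}$, for some function $K$ and an absolute constant $C$?
\end{question}

We also leave open Breuillard's question, recorded in \cite{CHL}, of whether the height gap in $\GL_d(\Qbar)$ is bounded below by a fixed negative power of $d$. There the orders of torsion elements may grow with $d$, and the bound $(2d)^{C_1q}$ is no longer polynomial.

\end{document}
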